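# Learning mixtures of product distributions in polynomial time from a nearly optimal number of samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that any mixture of $k$ product distributions on $[\ell]^d$ can be properly learned to total variation error $\varepsilon$ from $(d\ell/\varepsilon^2)\cdot\mathrm{poly}(k,\log(d\ell/\varepsilon))$ samples, in polynomial time for every fixed $k$ and $\ell$. For fixed $k$, this sample size is optimal up to logarithmic factors. The best previous general bound for a polynomial-time learner was $(d/\varepsilon)^{O(k)}$. We assume no separation, rank condition, minimum weight or bound on the marginals. We also give an improper learner running in time $(kd\ell/\varepsilon)^{O(k)}$, improving the exponent $O(k^2)$ of Chen and Moitra.

## 1. Introduction

A *$k$-mixture* is a convex combination of at most $k$ product distributions on $[\ell]^d$, also known as a latent class model. Given independent samples from an unknown $k$-mixture $f$, we want a distribution $\hat f$ with $\|\hat f-f\|_1\le\varepsilon$. A learner is *proper* if $\hat f$ is itself a $k$-mixture.

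### Previous results

The problem goes back to Kearns et al. [14]. Polynomial-time algorithms for $k=2$ are due to Freund and Mansour [10] and to Cryan, Goldberg and Goldberg [5]. Feldman, O'Donnell and Servedio [8] handled every fixed $k$ and $\ell$. Chen and Moitra [4] improved the running time for $\ell=2$, and proved a $d^{\Omega(\sqrt k)}$ statistical query lower bound. Sharper guarantees are known under nondegeneracy or separation assumptions [11, 13].

With exponential time, a standard covering argument needs only $\tilde O(kd\ell/\varepsilon^2)$ samples. The known efficient algorithms need far more. The table shows the case $\ell=2$.

| | Samples | Time | Proper |
|---|---|---|---|
| Covering argument | $\tilde O(kd/\varepsilon^2)$ | exponential in $kd$ | yes |
| [8], samples as counted in [1] | $\tilde O((d/\varepsilon)^{4(k+1)})$ | $(d/\varepsilon)^{O(k^3)}$ | yes |
| [4] | $O_k((d/\varepsilon)^{O(k^2)})$ | $O_k((d/\varepsilon)^{O(k^2)})$ | no |
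| **Theorem 1** | $\tilde O(\mathrm{poly}(k)\,d/\varepsilon^2)$ | $(kd/\varepsilon)^{O(k^2)}$ | yes |
| **Theorem 2** | $(kd/\varepsilon)^{O(k)}$ | $(kd/\varepsilon)^{O(k)}$ | no |

Even for $k=2$ with probabilities bounded away from zero, the bound recorded in [1] is $\tilde O(d^2/\varepsilon^4)$. Acharya et al. [1] drew attention to such polynomial gaps in high-dimensional mixture learning. He and Cheng [12] recently closed the gap for Gaussian location mixtures with bounded means. To my knowledge it has remained open for product mixtures.

### New results

Let $\ell\ge2$ and $0<\varepsilon<1/2$. Running time counts real arithmetic operations. Eigendecompositions and Euclidean projections onto polytopes are treated as exact polynomial-time primitives.

**Theorem 1.** There are an absolute constant $C$ and an algorithm that, given
$$\frac{d\ell}{\varepsilon^2}\Big(k\log\frac{2d\ell}{\varepsilon}\Big)^C$$
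samples from any $k$-mixture $f$, runs in time $(kd\ell/\varepsilon)^{O(k^2\ell)}$ and, with probability at least $9/10$, outputs a $k$-mixture $\hat f$ with $\|\hat f-f\|_1\le\varepsilon$.

Already for $k=1$, $\Omega(d\ell/\varepsilon^2)$ samples are necessary (Section 10). So Theorem 1 closes the gap up to a factor $\mathrm{poly}(k,\log(d\ell/\varepsilon))$. We do not optimize this factor.

**Theorem 2.** There is an algorithm that, given samples from any $k$-mixture $f$, runs in time $(kd\ell/\varepsilon)^{O(k)}$ and, with probability at least $9/10$, outputs an explicit mixture $\hat f$ of product distributions with $\|\hat f-f\|_1\le\varepsilon$.

This narrows the range for the exponent of $d$ to between $\sqrt k$ and $k$, but does not determine it. The exponent in Theorem 2 does not depend on $\ell$, which gives the following corollary. The earlier algorithm for this class [9] has exponent $O(k^3)$ and needs bounds on the parameters.

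**Corollary 3.** Mixtures of $k$ arbitrary nondegenerate axis-aligned Gaussians in $\mathbb R^d$ can be learned improperly to total variation error $\varepsilon$ in time $(kd/\varepsilon)^{O(k)}$.

### The idea

Our approach has a parallel in the analysis of factor-assisted density estimation by Chakraborty and Dunson [3]. Rather than bounding the error of a spectral estimate in norm, they keep its first-order term and bound only the remainder. They also show that a projection in the subsequent regression annihilates the first-order error.

Here, with $n$ samples, a spectral step locates the components only to accuracy about $(d\ell/n)^{1/4}$. The second-order remainder of the density is then of the desired order $(d\ell/n)^{1/2}$. We estimate the first-order term by projected regressions and remove it, as in Le Cam's one-step method. A related use of regressions for Gaussians appears in [12].

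The difficulty is that the mixture need not be identifiable, so the first-order terms of different components can cancel almost exactly. The main new ingredient is that slight random resampling of the coordinates preserves the $L^1$ norm of such signed combinations (Lemma 9). As a consequence, a few robust statistics control the whole first-order term (Proposition 11).

## 2. Notation and the main proposition

Put $m=d\ell$. Vectors in $\mathbb C^m$ have entries $v(i,a)$, for $i\in[d]$ and $a\in[\ell]$, and blocks $v^i=v(i,\cdot)$. For $G\subseteq[d]$, we write $v^G$ and $v^{-G}$ for the restrictions to the blocks inside and outside $G$. Arithmetic on vectors is entrywise.

Let $\Delta$ be the set of vectors whose blocks are probability vectors. Let $\mathcal U$ be the space of real vectors whose blocks sum to zero. Define
$$P(v)=\bigotimes_i v^i,\qquad P'(v)[u]=\sum_i u^i\otimes P(v^{-\{i\}}).$$
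These are functions on $[\ell]^d$, with each factor placed in its own coordinate. The target is $f=\sum_{j=1}^kw_jP(p_j)$, with $p_j\in\Delta$ and $w_j>0$. Repeated components are allowed.

We write $\mu[g]=\sum_x\mu(x)g(x)$. The symbols $\langle\cdot,\cdot\rangle$ and $|\cdot|$ denote the Euclidean inner product and norm. For $X\sim f$, let $Z(i,a)=\mathbf 1\{X_i=a\}$.

Fix a sample size $n$, a failure parameter $\beta\le1/10$, and a number $\lambda\ge10\log(kmn/\beta)$. We write
$$A\lesssim B\quad\text{if}\quad A\le(k\lambda/\beta)^{C}B\ \text{ for an absolute constant }C.$$

A *test* is a vector $b\in[-1,1]^m$. By Bernstein's inequality, under component $j$ the statistic $\langle b,Z\rangle$ lies in the interval
$$I_j(b)=\langle b,p_j\rangle\pm\Big(\sqrt{2\lambda\langle b^2,p_j\rangle}+2\lambda\Big)$$
except with probability at most $2e^{-\lambda}$. We say that $b$ *splits* $f$ if some integer $\theta$ lies outside all these intervals and has at least one of them on each side. Thresholding at $\theta$ then separates the components into two nonempty groups almost without error.

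**Proposition 4.** From $3n$ samples one can compute, in time $(kmn)^{O(k^2\ell)}$, a list of $(kmn)^{O(k\ell)}$ tests and a list of $k$-mixtures with the following property. With probability $1-O(\beta)$, either some listed test splits $f$, or some listed mixture $\hat f$ satisfies $\|\hat f-f\|_1\lesssim\sqrt{m/n}$.

Sections 3–7 prove this, using three independent samples of size $n$. We assume $n\ge(k\lambda/\beta)^{C}m$ for a sufficiently large absolute $C$. Otherwise any $\hat f$ satisfies the bound.

## 3. A reference vector and the splitting tests

Let $\bar p=\mathbb EZ=\sum_jw_jp_j$, and let $\hat p$ be the mean of $Z$ over the first sample. Define
$$r=\frac{\hat p+1/m}{1+1/d}\in\Delta,\qquad \|v\|^2=\sum_{i,a}\frac{|v(i,a)|^2}{r(i,a)}.$$

With probability at least $1-\beta$, Bernstein's inequality gives $|\hat p-\bar p|\le\sqrt{2\lambda\bar p/n}+\lambda/n\le(\bar p+1/m)/2$ in every entry. On this event,
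$$r\ge\frac1{2m},\qquad \bar p\le4r,\qquad\|r-\bar p\|\le4.\tag{1}$$
For the last bound, note that $\|\hat p-\bar p\|^2\le16\lambda m/n+4\lambda^2m^2/n^2\le1$, and that $r-\hat p=1/m-r/d$ has norm at most $\sqrt2+1$. From now on we fix $r$ satisfying (1).

**Lemma 5.** If $b$ does not split $f$, then
$$\max_j\langle b,p_j\rangle-\min_j\langle b,p_j\rangle\le3k\sqrt{\lambda\max_j\langle b^2,p_j\rangle}+5k\lambda.\tag{2}$$
If also $b\ge0$, then
$$\max_j\langle b,p_j\rangle\le8\langle b,r\rangle+19k^2\lambda.\tag{3}$$

*Proof.* Every gap in the union of the $k$ intervals has length at most $1$. This gives (2). For (3), use $b^2\le b$, the bound $\min_j\langle b,p_j\rangle\le\langle b,\bar p\rangle\le4\langle b,r\rangle$, and $3k\sqrt{\lambda t}\le t/2+9k^2\lambda/2$. ∎

For $q\in\Delta$, put
$$b_q=\frac{q-r}{q+r},\qquad\chi(q)=\sum_{i,a}\frac{(q-r)^2}{q+r}.$$

**Lemma 6.** Let $L=Ck^2\lambda$ for a large absolute constant $C$. If neither $b_q$ nor $b_q^2$ splits $f$, and $\|p_j-q\|\le1$ for some $j$, then $\chi(q)\le L$.

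*Proof.* Write $b=b_q$ and $\chi=\chi(q)$. Then $\langle b,q-r\rangle=\chi$ and $\langle b^2,r\rangle\le\chi$. By Cauchy–Schwarz, $|\langle b,v\rangle|\le\sqrt\chi\,\|v\|$ for every $v$. Using (1), then (2) for $b$ and (3) for $b^2$, we get
$$\chi\le5\sqrt\chi+\langle b,p_j-\bar p\rangle\le5\sqrt\chi+3k\sqrt{\lambda(8\chi+19k^2\lambda)}+5k\lambda.$$
Hence $\chi=O(k^2\lambda)$. ∎

## 4. The spectral step

The next lemma needs no spectral gap. The device of guessing a maximum-volume set of coordinates comes from [8, 4].

**Lemma 7.** Suppose that $\Pr(\|Z\|^2>R)\le2e^{-\lambda}$, where $R\ge1$ and $n\ge(k\lambda/\beta)^CR$. From $n$ fresh samples one can compute, in time $n^{O(k)}$, a list $\mathcal L_S\subset\Delta^{-S}$ for each $S\subseteq[d]$ with $|S|\le k$. With probability $1-O(\beta)$, there is an $S$ such that, for every $j$,
$$\min_{q\in\mathcal L_S}w_j\|p_j^{-S}-q\|^2\lesssim\sqrt{R/n}.$$

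*Proof.* Let $\Theta$ be the $m\times k$ matrix with columns $\sqrt{w_j}\,p_j/\sqrt r$. Let $\Theta_G$ consist of its rows in the blocks $G$, and put $\Gamma_G=\Theta_G^\top\Theta_G=\sum_{i\in G}\Gamma_i$.

*Step 1: two groups, each dominated by its complement.* Write each $\Gamma_i$ as a sum of $k$ matrices $vv^\top$. Among all the vectors $v$ that occur, choose a maximum-volume basis of their span. Let $S$ be the set of coordinates from which the basis vectors come. By Cramer's rule, every $v$ has coefficients in $[-1,1]$ in this basis. Therefore $vv^\top\preceq k\Gamma_S$, and $\Gamma_i\preceq k^2\Gamma_S$ for all $i$.

The algorithm draws independent uniform signs $\sigma_i$ and sets $G_\pm=\{i\notin S:\sigma_i=\pm1\}$. Put
$$\kappa=4k^3/\beta,\qquad\Gamma_*=\Gamma_{[d]\setminus S}+\kappa\Gamma_S,\qquad\tilde\Gamma_i=\Gamma_*^{-1/2}\Gamma_i\Gamma_*^{-1/2},$$
with inverses taken on the range. Then
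$$\mathbb E\Big\|\sum_{i\notin S}\sigma_i\tilde\Gamma_i\Big\|_F^2=\sum_{i\notin S}\operatorname{tr}\tilde\Gamma_i^2\le\frac{k^2}\kappa\cdot k=\frac\beta4.$$
So, with probability at least $1-\beta$, we have $\pm(\Gamma_{G_+}-\Gamma_{G_-})\preceq\Gamma_*/2$. This gives $\Gamma_{G_\pm}\preceq3\Gamma_{G_\mp}+\kappa\Gamma_S$. Consequently,
$$\Gamma_G\preceq\kappa\Gamma_H\qquad\text{for }G\in\{G_+,G_-\}\text{ and }H=[d]\setminus G.\tag{4}$$

*Step 2: concentration.* Let $Y=Z/\sqrt r$ and $\Sigma=\mathbb EYY^\top$, and let $\hat\Sigma$ be the empirical version of $\Sigma$. By conditional independence and (1), $\Sigma-\Theta\Theta^\top$ is block diagonal and lies between $0$ and $4I$. Thus
$$|u|_\Sigma^2:=u^\top(I+\Sigma)u\le5|u|^2+|\Theta^\top u|^2.$$

The vector $\tilde Y=(I+\Sigma)^{-1/2}Y\mathbf 1\{|Y|^2\le R\}$ satisfies $|\tilde Y|^2\le R$ and $\mathbb E\tilde Y\tilde Y^\top\preceq I$. By the matrix Bernstein inequality [16], its empirical second moment has operator-norm error $O(\sqrt{R\lambda/n})$, except with probability $2me^{-\lambda}$. No sample is truncated, except with probability $2ne^{-\lambda}$. Since $|Y|^2\le2md$ always, truncation changes the expected second moment by at most $1/n$. Hence, with probability $1-O(\beta)$,
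$$|u^\top(\hat\Sigma-\Sigma)v|\le\xi|u|_\Sigma|v|_\Sigma\quad\text{for all }u,v,\qquad\xi=O(\sqrt{R\lambda/n}).\tag{5}$$
The assumption on $n$ ensures that $12\xi\sqrt\kappa\le1$.

*Step 3: the subspaces.* Take $G,H$ as in (4). Let $V_G$ be spanned by the top $k$ left singular vectors of
$$B=\hat\Sigma_{GH}(I+\hat\Sigma_{HH})^{-1/2},$$
or be the whole space if $B$ has at most $k$ rows. Below, $u$ is supported on $G$ and $v$ on $H$, so that $u^\top\Sigma v=u^\top\Theta_G\Theta_H^\top v$.

If $\Theta_G^\top u=0$, then (5) gives $|B^\top u|\le4\xi|u|$. Such $u$ form a subspace of codimension at most $k$. So the $(k+1)$st singular value of $B$ is at most $4\xi$.

Now let $u\perp V_G$ be a unit vector. By the preceding paragraph and (5), $|u^\top\hat\Sigma v|\le5\xi|v|_\Sigma$ for every $v$. Put $y=\Theta_G^\top u$. By (4), $\Theta_G=F\Theta_H$ for a matrix $F$ of operator norm at most $\sqrt\kappa$. The vector $v=F^\top u$ therefore satisfies $\Theta_H^\top v=y$ and $|v|\le\sqrt\kappa$. Hence
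$$|y|^2=u^\top\Sigma v\le6\xi|u|_\Sigma|v|_\Sigma\le6\xi\sqrt\kappa\,(5+|y|^2),$$
which gives $|y|^2\le60\xi\sqrt\kappa$. Every column of $\Theta_G$ is thus within squared distance $60\xi\sqrt\kappa\lesssim\sqrt{R/n}$ of $V_G$.

*Step 4: the lists.* For each possible $S$, take a $1/n$-net, of size $n^{O(k)}$, of the ball of radius $n$ in $V_{G_+}\oplus V_{G_-}$. This ball contains the projection of every $(p_j/\sqrt r)^{-S}$. Multiply each net point by $\sqrt r$ and project it onto the convex set $\Delta^{-S}$ in the norm $\|\cdot\|$. The projection does not increase the distance to any $p_j^{-S}$. The resulting points form $\mathcal L_S$. ∎

## 5. Slight noise preserves the $L^1$ norm

**Lemma 8.** Let $L\ge1$ and $\chi(q)\le L$. If $z\in\mathbb C$ has $|z|\le1/L$, and $u\in\mathbb C^m$ has zero block sums and $\|u\|\le L^{-1/2}$, then
$$\|P(q+z(r-q)+u)\|_1\le C_0:=e^{22}.$$
The same bound holds on any subset of the coordinates.

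*Proof.* Put $v=z(r-q)+u$. Entrywise,
$$|q+v|\le q+\operatorname{Re}v+\min\{2|v|,\ |v|^2/(2q)\}.$$
The $L^1$ norm of a product is the product of the $L^1$ norms, and $v$ has zero block sums. It therefore suffices to bound the sum of these minima by $22$.

Let $\Lambda$ be the set of entries with $q<r/2$. On $\Lambda$ we have $(q-r)^2/(q+r)\ge r/6$, so $\sum_\Lambda r\le6L$. Hence
$$\sum_\Lambda|v|\le6L|z|+\sqrt{6L}\,\|u\|\le6+\sqrt6.$$
Outside $\Lambda$, we have $\sum|v|^2/(2q)\le3|z|^2\chi(q)+2\|u\|^2\le5$. Finally, $2(6+\sqrt6)+5<22$. ∎

Cauchy's estimate and the Schwarz lemma now give the following bounds. For $e\in\mathcal U$ with $\|e\|\le L^{-1/2}$,
$$\|P(q+e)-P(q)\|_1\le2C_0\sqrt L\,\|e\|,\qquad\|P(q+e)-P(q)-P'(q)[e]\|_1\le3C_0L\|e\|^2.\tag{6}$$
For every $u\in\mathcal U$ and $|z|\le1/L$,
$$\|P'(q+z(r-q))[u]\|_1\le C_0\sqrt L\,\|u\|.\tag{7}$$

Let $T_z$ be the tensor product, over the coordinates $i$, of the maps $v\mapsto(1-z)v+z(\sum_av(a))\,r^i$. For $z\in[0,1]$, it resamples each coordinate from $r$ with probability $z$, so it contracts $L^1$. For all complex $z$,
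$$T_zP(q)=P(q+z(r-q)),\qquad T_zP'(q)[u]=(1-z)P'(q+z(r-q))[u].\tag{8}$$

**Lemma 9.** Let $s\ge1$ be an integer and $\gamma=1/(8Ls^2)$. If a real function $\mu$ satisfies $\|T_z\mu\|_1\le B$ for all complex $|z|\le1/L$, then
$$\|\mu\|_1\le2\|T_\gamma\mu\|_1+3\cdot2^{-s}B.$$

*Proof.* Let $F(z)=(T_z\mu)[\operatorname{sign}\mu]$. Then $F(0)=\|\mu\|_1$, and $|F|\le\|\mu\|_1$ on $[0,1]$. By Cauchy's estimate, the degree-$s$ Taylor polynomial $F_s$ satisfies $|F-F_s|\le2^{-s}B$ on $[0,1/(2L)]$.

Markov's polynomial inequality says that a polynomial $p$ of degree $s$ obeys $\max|p'|\le(2s^2/a)\max|p|$ on an interval of length $a$. So on $[0,1/(2L)]$ we have $|F_s'|\le4Ls^2(\|\mu\|_1+2^{-s}B)$. Therefore
$$\|T_\gamma\mu\|_1\ge F(\gamma)\ge\|\mu\|_1-\tfrac12\big(\|\mu\|_1+2^{-s}B\big)-2^{-s}B.\qquad∎$$

From now on, put $\tau=1/n$ and $s=\lceil\log_2(3C_0n)\rceil$. Then $3\cdot2^{-s}C_0\le\tau$ and $1/\gamma\lesssim1$.

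## 6. A few statistics control the first-order term

This section uses only simulation from known distributions. It uses no samples from $f$.

**Lemma 10.** Let $\mu_1,\dots,\mu_D$ be explicit linear combinations of product distributions. Suppose that $D$, the number of terms, and the absolute values of the coefficients are at most $n^{O(1)}$. In time $n^{O(1)}$, with failure probability at most $n^{-2}$, one can find efficiently computable functions $g_1,\dots,g_D$ with values in $[-1,1]$, and vectors $\alpha_1,\dots,\alpha_D\in\mathbb R^D$, such that
$$|\alpha_{t,j}-\mu_j[g_t]|\le\tau,\qquad\Big\|\sum_jc_j\mu_j\Big\|_1\le2\sum_t|\langle c,\alpha_t\rangle|+\tau\|c\|_1\quad\text{for all }c\in\mathbb R^D.$$

*Proof.* Let $\pi$ be the uniform mixture of all the product distributions that occur. Put $\phi=(\mu_j/\pi)_j$, which is bounded by $n^{O(1)}$, and $g_c=\operatorname{sign}\langle c,\phi\rangle$. Let $\alpha(c)$ be the average of $g_c\phi$ over $N'$ draws from $\pi$.

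The functions $g_c$ realize at most $(N'+1)^{2D}$ patterns on $N'$ points. By symmetrization and Hoeffding's inequality, $N'=n^{O(1)}$ draws ensure $|\alpha(c)_j-\mu_j[g_c]|\le\tau$ for all $c$ and $j$, with the stated probability. In particular,
$$\Big\|\sum_jc_j\mu_j\Big\|_1=\sum_jc_j\mu_j[g_c]\le\langle c,\alpha(c)\rangle+\tau\|c\|_1.$$

The point $\alpha(c)$ maximizes $\langle c,\cdot\rangle$ over the finite set $\{\alpha(c'):c'\in\mathbb R^D\}$. So we can optimize linear functions over this set. Awerbuch and Kleinberg [2] show that polynomially many such optimizations find a 2-approximate barycentric spanner. This is a set of at most $D$ points $\alpha(c_t)$ such that every point of the set is a linear combination of them with coefficients in $[-2,2]$. Take $g_t=g_{c_t}$ and $\alpha_t=\alpha(c_t)$, padding with zeros if necessary. ∎

Fix $q_1,\dots,q_k\in\Delta$ and a nonempty set $J\subseteq[k]$ with $\chi(q_j)\le L$ for $j\in J$. For $u=(u_j)_{j\in J}\in\mathcal U^J$, put
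$$h(u)=\sum_{j\in J}P'(q_j)[u_j],\qquad\|u\|^2=\sum_{j\in J}\|u_j\|^2.$$

A *random group* is a subset of $[d]$ that contains each coordinate independently with probability $\gamma$. Draw a family $\mathcal G$ of $\lceil(3/\gamma)\log(17^kd/\beta)\rceil\lesssim1$ independent random groups.

For each $G\in\mathcal G$, apply Lemma 10 to the distributions $P(q_j^{-G})$, $j\in J$. This gives at most $k$ functions $g_{G,t}$, **which do not depend on the coordinates in $G$**, and vectors $\alpha_{G,t}\in\mathbb R^J$.

Let $\Pi_G$ be the projection, orthogonal for $\|\cdot\|$, onto the orthogonal complement of all $k$ vectors $q_1^G,\dots,q_k^G$. Define a Hilbert norm on $\mathcal U^J$ by
$$M(u)^2=\sum_{G,t}\Big\|\Pi_G\sum_{j\in J}\alpha_{G,t,j}u_j^G\Big\|^2+\tau^2\|u\|^2.$$

**Proposition 11.** In time $n^{O(1)}$ one can construct these objects, together with $D\lesssim1$ functions $\psi_1,\dots,\psi_D$ with values in $[-1,1]$, such that with probability $1-O(\beta)$,
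$$\|h(u)\|_1\lesssim M(u)+\sum_t|h(u)[\psi_t]|\qquad\text{for all }u\in\mathcal U^J.$$

*Proof.* For $c\in\mathbb R^J$, define the norms
$$|c|_G=\Big\|\sum_jc_jP(q_j^{-G})\Big\|_1+\tau\|c\|_1.$$
Marginalization contracts $L^1$, so $|c|_G\le|c|_{\{i\}}$ whenever $i\in G$. Write $u(i,a)=(u_j(i,a))_{j\in J}$, and put
$$A(u)^2=\sum_{i,a}\frac{|u(i,a)|_{\{i\}}^2}{r(i,a)}.$$
Note that $A(u)\ge\tau\|u\|$.

*Step 1: $\|h(u)\|_1\lesssim A(u)$.* By (7), (8) and Lemma 9,
$$\|h(u)\|_1\le2\|T_\gamma h(u)\|_1+2\tau\sqrt{kL}\,\|u\|.$$
Expanding the products in (8) gives the following identity, with expectation over a random group $G$:
$$T_\gamma h(u)=\frac{1-\gamma}{\gamma}\,\mathbb E_G\sum_jP(q_j^{-G})\otimes P'(r^G)[u_j^G].\tag{9}$$

Fix $G$. For an assignment $y$ of the coordinates outside $G$, let $v_y=\sum_jP(q_j^{-G})(y)\,u_j^G$. The $L^1$ norm of the sum in (9) equals $\sum_y\|P'(r^G)[v_y]\|_1$.

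Under $P(r^G)$, the ratio $P'(r^G)[v_y]/P(r^G)$ is a sum of independent centered variables, with total variance $\|v_y\|^2$. Hence $\|P'(r^G)[v_y]\|_1\le\|v_y\|$.

All the $v_y$ lie in one space of dimension at most $k$. For each vector $e$ of a $\|\cdot\|$-orthonormal basis of that space,
$$\sum_y|\langle e/r,v_y\rangle|\le\sum_{i\in G,\,a}\frac{|e(i,a)|\;|u(i,a)|_G}{r(i,a)}\le A(u).$$
So $\sum_y\|v_y\|\le kA(u)$, and $\|T_\gamma h(u)\|_1\le kA(u)/\gamma$. This proves Step 1.

*Step 2: the sampled groups suffice.* Fix $i$ and $c$, and let $\mu=\sum_jc_jP(q_j^{-\{i\}})$. Then
$$T_\gamma\mu=\mathbb E\Big[P(r^{G\setminus\{i\}})\otimes\sum_jc_jP(q_j^{-G})\ \Big|\ i\in G\Big].$$
Lemmas 8 and 9, with $B=C_0\|c\|_1$, give $|c|_{\{i\}}\le2\,\mathbb E[\,|c|_G\mid i\in G\,]$. We also have $|c|_G\le|c|_{\{i\}}$ when $i\in G$. So with probability at least $\gamma/3$, a random group satisfies both $i\in G$ and $|c|_G\ge|c|_{\{i\}}/4$.

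The unit sphere of $|\cdot|_{\{i\}}$ has a $1/8$-net of size at most $17^k$. A union bound over these nets and over $i$ shows that, with probability at least $1-\beta$,
$$|c|_{\{i\}}\le8\max_{G\in\mathcal G:\,i\in G}|c|_G\qquad\text{for all }i\text{ and }c.$$
Bound the right side by Lemma 10 and take $c=u(i,a)$. Squaring, dividing by $r(i,a)$, summing, and using Step 1, we obtain
$$\|h(u)\|_1^2\lesssim\sum_{G,t}\Big\|\sum_j\alpha_{G,t,j}u_j^G\Big\|^2+\tau^2\|u\|^2.\tag{10}$$

*Step 3: the directions removed by the projections.* Let $K\subseteq\mathcal U^J$ be the subspace on which $\Pi_Gu_j^G=u_j^G$ for all $G\in\mathcal G$ and $j\in J$. Its codimension is $D\le k^2|\mathcal G|\lesssim1$. On $K$, inequality (10) says that $\|h(u)\|_1\lesssim M(u)$.

Let $y_1,\dots,y_D$ be an $M$-orthonormal basis of the $M$-orthogonal complement of $K$. Their entries are at most $1/\tau$ in absolute value. Each $h(y_l)$ is a linear combination of product distributions, namely the $P(q_j)$ with one marginal replaced by a point mass. Apply Lemma 10 to $h(y_1),\dots,h(y_D)$, and call the resulting functions $\psi_t$.

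Write $u=u'+u''$, with $u'\in K$ and $u''=\sum_lc_ly_l$. Both $M(u')$ and $|c|$ are at most $M(u)$. Thus $\|h(u')\|_1\lesssim M(u)$, and
$$\|h(u'')\|_1\le2\sum_t|h(u'')[\psi_t]|+(2D+1)\tau\|c\|_1.$$
Since $|h(u'')[\psi_t]|\le|h(u)[\psi_t]|+\|h(u')\|_1$, the proposition follows. ∎

## 7. The correction step: proof of Proposition 4

**The tests.** Run Lemma 7 on the second sample. Extend each point of each $\mathcal L_S$ to the coordinates in $S$, using all probability vectors whose entries are multiples of $1/n$. This gives a list $\mathcal L\subset\Delta$ of size $n^{O(k\ell)}$. The listed tests are $b_0=1/(2mr)$, together with $b_q$ and $b_q^2$ for all $q\in\mathcal L$.

If $b_0$ splits $f$, we are done. Otherwise (3) gives $\langle b_0,p_j\rangle=O(k^2\lambda)$ for all $j$. Since $\|Z\|^2=2m\langle b_0,Z\rangle$, Lemma 7 applies with $R=O(k^2\lambda m)$.

Hence there is a known number $\eta$, with $\sqrt{m/n}\le\eta\lesssim\sqrt{m/n}$, such that with probability $1-O(\beta)$ some $q_1,\dots,q_k\in\mathcal L$ satisfy
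$$w_j\|p_j-q_j\|^2\le\eta\qquad\text{for all }j\in[k].\tag{11}$$
We may assume that no listed test splits $f$.

**Guessing.** The algorithm tries all $(q_1,\dots,q_k)\in\mathcal L^k$ and all nonnegative multiples $\omega_1,\dots,\omega_k$ of $\eta$ with sum at most $1$. It sets $J=\{j:\omega_j\ge L\eta\}$, and skips the guess if $J$ is empty. Each of these $n^{O(k^2\ell)}$ guesses will produce one candidate in time $n^{O(1)}$.

We analyze one guess that satisfies (11) and has $\omega_j=\eta\lfloor w_j/\eta\rfloor$. For this guess $J$ is nonempty, by our assumption on $n$. For $j\in J$ we have $\|p_j-q_j\|^2\le1/L$, so Lemma 6 gives $\chi(q_j)\le L$. For $j\notin J$ we have $w_j\le(L+1)\eta$.

**Linearization.** Define
$$\mathcal K=\{u\in\mathcal U^J:\ q_j+u_j/\omega_j\in\Delta,\ \ \|u_j\|^2\le\omega_j\eta\ \text{ for all }j\in J\},$$
$$f_u=\sum_{j\in J}\omega_jP(q_j+u_j/\omega_j).$$
The set $\mathcal K$ is convex. It contains the point $u^*$ given by $u_j^*=\omega_j(p_j-q_j)$. By (6) and the bounds on the weights,
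$$\|f_u-f_0-h(u)\|_1\lesssim\eta\ \ \text{ for all }u\in\mathcal K,\qquad\|f-f_{u^*}\|_1=1-\sum_{j\in J}\omega_j\lesssim\eta.\tag{12}$$

**The convex program.** Construct the objects of Proposition 11. On the third sample, let $\hat y_{G,t}$ be the average of $g_{G,t}(X)\,\Pi_GZ^G$, and let $\hat\psi_t$ be the average of $\psi_t(X)$. Find $\hat u\in\mathcal K$ that minimizes, to within $O(\eta)$, the convex function
$$\Phi(u)=\sum_{G,t}\Big\|\hat y_{G,t}-\Pi_G\sum_{j\in J}\alpha_{G,t,j}u_j^G\Big\|+\sum_t\big|\hat\psi_t-(f_0+h(u))[\psi_t]\big|.$$
The candidate is the $k$-mixture $f_{\hat u}/\sum_{j\in J}\omega_j$.

This takes time $n^{O(1)}$. The coefficients in the second sum are expectations under known product distributions, so simulation determines $\Phi$ on $\mathcal K$ to within $\eta$, except with probability $\beta$. The set $\mathcal K$ contains a ball of $\mathcal U^J$ of radius $n^{-O(1)}$, found by moving each $q_j$ slightly toward $r$. The ellipsoid method therefore applies.

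**The true parameter fits.** We claim that $\Phi(u^*)\lesssim\eta$ with probability at least $1-\beta$.

Given the component, $g_{G,t}(X)$ and $Z^G$ are independent. Also $\Pi_Gq_j^G=0$ for every $j\in[k]$. Hence
$$\mathbb E\hat y_{G,t}=\sum_{j=1}^kw_j\,P(p_j)[g_{G,t}]\;\Pi_G(p_j-q_j)^G.$$
By (11), a term with $j\notin J$ has norm at most $\sqrt{w_j\eta}\lesssim\eta$. For $j\in J$, (6) gives
$$\big|w_jP(p_j)[g_{G,t}]-\omega_j\alpha_{G,t,j}\big|\cdot\|p_j-q_j\|\le\eta+\tau+2C_0\sqrt L\,\omega_j\|p_j-q_j\|^2\lesssim\eta.$$
This is where the projection is used: the spectral error enters only through its square.

Thus each term of the first sum in $\Phi(u^*)$ has bias $\lesssim\eta$. By (12), so does each term of the second sum. The variances satisfy
$$\mathbb E\|\hat y_{G,t}-\mathbb E\hat y_{G,t}\|^2\le\frac{\mathbb E\|Z\|^2}{n}\le\frac{4m}n,\qquad\operatorname{Var}\hat\psi_t\le\frac1n.$$
There are $\lesssim1$ terms, so $\mathbb E\Phi(u^*)\lesssim\eta$. Markov's inequality proves the claim.

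**Conclusion.** It follows that $\Phi(\hat u)\lesssim\eta$ as well. By the triangle inequality and $\|\hat u-u^*\|\le2$,
$$M(\hat u-u^*)+\sum_t|h(\hat u-u^*)[\psi_t]|\le\Phi(\hat u)+\Phi(u^*)+2\tau\lesssim\eta.$$
Proposition 11 gives $\|h(\hat u)-h(u^*)\|_1\lesssim\eta$. Then (12) gives $\|f_{\hat u}-f\|_1\lesssim\eta$, and normalizing $f_{\hat u}$ costs $\lesssim\eta$. ∎

## 8. Proof of Theorem 1

Draw $k$ independent batches, numbered $0,\dots,k-1$, each of size $N=\lceil(m/\varepsilon^2)(k\log(2m/\varepsilon))^{C}\rceil$. Set $\beta=c/k$ for a small absolute constant $c$, and set $\lambda=10\log(kmN/\beta)$.

**Generating candidates.** Consider the following procedure with choices. A node has a depth $t$, a region $\mathcal A\subseteq[\ell]^d$, and a component count $k'$. The root has $t=0$, $\mathcal A=[\ell]^d$ and $k'=k$. At a node, run Proposition 4 with $k'$ components on the points of batch $t$ that lie in $\mathcal A$. Then do one of the following:

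1. Stop, and return a fixed product distribution.
2. Stop, and return one of the listed $k'$-mixtures.
3. Choose a listed test $b$, an integer $\theta\in[-d,d]$, and positive integers $k_1,k_2$ with sum $k'$. Create two children with these counts, dividing $\mathcal A$ according to whether $\langle b,Z\rangle>\theta$.

Finally, mix the outputs of the leaves, with weights chosen from a grid of mesh at most $\varepsilon/k$. Every run returns a $k$-mixture.

There are at most $k-1$ internal nodes, each with $N^{O(k\ell)}$ choices. A leaf has $N^{O(k'^2\ell)}$ choices, and the counts $k'$ of the leaves sum to $k$. So all runs can be enumerated in time $N^{O(k^2\ell)}$.

**One run is accurate.** We follow a run in which each node corresponds to a set $\mathcal C$ of $k'$ true components, of total weight $W$. We maintain that a fresh sample lies in $\mathcal A$ exactly when its component is in $\mathcal C$, except with probability $2te^{-\lambda}$.

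If $W<\varepsilon/k$, take option 1. Otherwise, condition on the earlier batches and choices. With probability $1-O(\beta)$, at least $WN/2$ points of batch $t$ come from $\mathcal C$, and these are exactly the points in $\mathcal A$. Given their number, the points that come from $\mathcal C$ are independent samples from the normalized submixture.

Apply Proposition 4 to this submixture. If a listed test splits it, take option 3 with that test, its threshold and the correct counts. This preserves the invariant. Otherwise take option 2 with a mixture whose error is $\lesssim\sqrt{m/(WN)}$.

The run has fewer than $2k$ nodes, so it succeeds with probability at least $0.95$ when $c$ is small. Option 1 and the rounding of the weights contribute error $O(\varepsilon)$. After weighting, the other leaves contribute $\lesssim\sqrt{m/N}$, which is at most $\varepsilon$ when $C$ is large.

**Selection.** We use the Scheffé tournament [6]. Given $Q$ distributions that can be sampled and evaluated, one of which is within $O(\varepsilon)$ of $f$, it selects one within $O(\varepsilon)$ of $f$ with probability at least $0.95$. It uses $O(\log Q/\varepsilon^2)$ fresh samples and $\mathrm{poly}(Q,1/\varepsilon)$ operations and evaluations. Here $\log Q=O(k^2\ell\log N)$, which fits the sample budget. Rescaling $\varepsilon$ and enlarging $C$ completes the proof. ∎

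## 9. Proofs of Theorem 2 and Corollary 3

**A dictionary.** Take $\beta$ to be a small constant and $\lambda=10\log(kmn/\beta)$. Construct $r$ as in Section 3. Since $\|Z\|^2\le2md$ always, Lemma 7 applies with $R=2md$, and no splitting is needed.

We have $\|P(p)-P(q)\|_1\le\|p-q\|_1\le\sqrt d\,\|p-q\|$. So with $n=\mathrm{poly}(km/\varepsilon)$, with probability $1-O(\beta)$ there are $S$ and $q_j\in\mathcal L_S$ such that
$$\sum_jw_j\|P(p_j^{-S})-P(q_j)\|_1\le\varepsilon^2.$$

Let $\mathcal Q$ consist of the uniform distribution and all products $\delta_x\otimes P(q)$, where $|S|\le k$, $x\in[\ell]^S$ and $q\in\mathcal L_S$. Then $|\mathcal Q|\le(km/\varepsilon)^{O(k)}$.

Expanding each $P(p_j^S)$ into point masses shows that $f$ is within $\varepsilon^2$ of a mixture of at most $k\ell^k$ members of $\mathcal Q$. Delete the weights below $\omega=\varepsilon^2/(k\ell^k)$ and renormalize. This gives a mixture $g^*$ of members of $\mathcal Q$, with all nonzero weights at least $\omega$ and with $\|f-g^*\|_1\le3\varepsilon^2$.

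**Fitting the weights.** We use the Soft-Bayes update of Orseau, Lattimore and Legg [15]. Put
$$H=3/\omega,\qquad T=\lceil H^2\varepsilon^{-4}\log|\mathcal Q|\rceil,\qquad a=H^{-1}\sqrt{\log|\mathcal Q|/T}.$$
Start with uniform weights $\pi_1$. For fresh samples $X_1,\dots,X_T$, set
$$g_t=\sum_{Q\in\mathcal Q}\pi_t(Q)\,Q,\qquad z_{Q,t}=\frac{Q(X_t)}{g_t(X_t)},\qquad\pi_{t+1}(Q)=\pi_t(Q)(1-a+az_{Q,t}).$$
Output $\hat f=T^{-1}\sum_tg_t$. The running time is $(km/\varepsilon)^{O(k)}$.

Each $\pi_t$ is a probability vector, so $\sum_t\log(1-a+az_{Q,t})\le\log|\mathcal Q|$ for every $Q$. Since $\log(1+x)\ge x-x^2$ for $x\ge-1/2$,
$$\frac1T\sum_t\big(\min\{z_{Q,t},H\}-1\big)\le\frac{\log|\mathcal Q|}{aT}+aH^2\le2\varepsilon^2.$$
Average this over $Q$ with the weights of $g^*$. Because $\omega H=3$, we obtain
$$\frac1T\sum_t\varphi_t(X_t)\le2\varepsilon^2,\qquad\text{where }\varphi_t=\min\{g^*/g_t,3\}-1.$$

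For $z\ge0$ we have $\min\{z,3\}-1\ge2(z-1)/(z+1)$. Hence
$$g^*[\varphi_t]\ge\sum_x\frac{(g^*-g_t)^2}{g^*+g_t}\ge\tfrac12\|g^*-g_t\|_1^2.$$
Also $|\varphi_t|\le2$, so $f[\varphi_t]\ge g^*[\varphi_t]-6\varepsilon^2$. The conditional mean of $\varphi_t(X_t)$ given the past is $f[\varphi_t]$. Taking expectations and using convexity gives $\mathbb E\|g^*-\hat f\|_1^2\le16\varepsilon^2$. Markov's inequality and a rescaling of $\varepsilon$ prove Theorem 2. ∎

**Proof of Corollary 3.** Put $\zeta=(\varepsilon/(10d))^2$. Cut each axis at the coordinates of $\mathrm{poly}(kd/\varepsilon)$ samples. With probability at least $0.99$, every resulting interval has mass at most $\zeta$ under the corresponding marginal of every component of weight at least $\varepsilon/k$.

Flatten each marginal: spread its mass uniformly on each bounded interval, and use a fixed density on each of the two unbounded ones. To bound the error, rescale the marginal to the standard normal density $\phi$. Intervals contained in $\{\phi\ge\sqrt\zeta\}$ have length at most $\sqrt\zeta$, so together they contribute at most $\sqrt\zeta\int|\phi'|$. The other intervals have total mass $O(\sqrt\zeta)$.

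Flattening therefore changes the mixture by $O(d\sqrt\zeta+\varepsilon)=O(\varepsilon)$. The vector of interval indices of a sample follows a $k$-mixture over an alphabet of size $\mathrm{poly}(kd/\varepsilon)$. Learn it by Theorem 2, and output the corresponding flattened density. ∎

## 10. The matching lower bound

For completeness, we recall why $\Omega(m/\varepsilon^2)$ samples are needed for $k=1$ and all sufficiently small $\varepsilon$.

We may assume that $\ell$ is even. Take $r$ uniform, and pair up the symbols in each coordinate. For $\sigma\in\{\pm1\}^{m/2}$, let $u_\sigma$ have entries $\pm\delta/(\ell\sqrt d)$ on each pair, oriented according to $\sigma$. Then $\|u_\sigma\|=\delta$, and $\mathrm{KL}(P(r+u_\sigma)\,\|\,P(r))\le\delta^2$.

There are $e^{\Omega(m)}$ sign vectors at pairwise Hamming distance at least $m/8$. For two of them, $\|P'(r)[u_\sigma-u_{\sigma'}]\|_1$ is the mean absolute value of a sum of independent centered variables. These variables are bounded by $2\delta$ and have total variance at least $\delta^2$. Comparing second and fourth moments shows that this mean is $\Omega(\delta)$.

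By (6) with $q=r$ and $L=1$, the distributions $P(r+u_\sigma)$ are therefore $\Omega(\delta)$ apart when $\delta$ is small. Take $\delta$ to be a large constant multiple of $\varepsilon$. Fano's inequality, or the two-point bound when $m$ is bounded, gives the claim.
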